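# Blow-up on the boundary for the cubic Schrödinger equation with Dirichlet conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the focusing cubic Schrödinger equation on a planar domain, with Dirichlet conditions, has finite-energy solutions that blow up on the boundary. This happens at every boundary point of every Lipschitz domain, corners included. The solutions have twice the ground-state mass and blow up at the rate $|\log(T-t)|/(T-t)$.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be open, and consider
$$i\partial_tu+\Delta u+|u|^2u=0,\qquad u(t)\in H_0^1(\Omega).\tag{1}$$
Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$ on $\mathbb R^2$, and put $M=\|Q\|_2^2$. Solutions of mass less than $M$ are global. Can a solution blow up on $\partial\Omega$, where it is required to vanish?

**Previous results.** Kavian [Ka] proved blow-up in star-shaped domains by a virial argument, which does not locate the singularity. Burq, Gérard and Tzvetkov [BGT] and Godet [Go] constructed solutions blowing up at prescribed interior points at the rate $(T-t)^{-1}$. Planchon and Raphaël [PR] constructed log-log blow-up at interior points.

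Banica [Ba] studied the boundary question for solutions of mass $M$. She proved that they cannot blow up on the boundary of a half-plane or at the vertex of a sector. In general domains, she proved that boundary blow-up would force $(T-t)\|\nabla u(t)\|_2\to\infty$, and she therefore expected it not to occur. To my knowledge, no example of boundary blow-up for (1) was known, for any mass or any domain.

**Theorem.** *Let $x_0\in\partial\Omega$. Suppose that near $x_0$, in suitable orthonormal coordinates, $\Omega$ is the region above the graph of a Lipschitz function. Then there are $T>0$ and a solution $u\in C([0,T);H_0^1(\Omega))$ of (1), with $\|u\|_2^2=2M$, such that as $t\uparrow T$,*
$$|u(t)|^2\rightharpoonup 2M\delta_{x_0},\qquad \|\nabla u(t)\|_2\sim\sqrt2\,\|\nabla Q\|_2\,\frac{|\log(T-t)|}{T-t}.$$
*More precisely, extend $u$ by zero. There are real phases $\Gamma_j(t,x)$, points $x_j(t)=x_0+O(T-t)$ and scales $\lambda_j(t)\sim(T-t)/|\log(T-t)|$ such that*
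$$\Big\|u(t)-\sum_{j=1}^2\frac{e^{i\Gamma_j}}{\lambda_j}Q\Big(\frac{\cdot-x_j}{\lambda_j}\Big)\Big\|_{H^1(\mathbb R^2)}\to0 .$$

The theorem covers smooth domains, exterior domains, polygons, half-planes and sectors. In particular, both of Banica's non-existence results fail at mass $2M$. It does not decide whether boundary blow-up can occur at mass exactly $M$ in a general domain.

**An analogy.** Marzuola and Pelinovsky [MP, §4.3] compare two concentrated solitons on a dumbbell graph through exponentially small corrections to their mass. At frequency $k^2$, the leading correction is $+\frac{16}3\pi k^2e^{-2\pi k}$ on a ring, where the soliton meets its own tail. On the central segment, of length $2L$, it is $-\frac{16}3Lk^2e^{-2Lk}$. The dominant term has the form (length) × (tail), and its sign selects the state.

**The idea.** A similar competition arises here. A Dirichlet wall has the unfavourable sign, like the segment. A second bubble in phase with the first has the favourable sign, like the ring. We send two bubbles towards $x_0$, keeping them much closer to each other than to the wall. Their overlap carries a mass surplus of the form (length) × (tail), which conservation of mass removes from the cores. This deficit makes the scales $o(T-t)$, so the bubbles fit inside $\Omega$ all the way to $x_0$.

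On $\mathbb R^2$, this dynamical effect of the overlap, and the resulting rate, were discovered by Martel and Raphaël [MR]. See also Chen [Ch] for the torus. We use the profile $Q+a\rho$ of [MR], the compactness scheme of Merle [Me], an energy–virial functional in the spirit of [RS], and a shooting argument as in [CMM].

Two new difficulties arise.

- The construction in [MR] relies on an exact symmetry exchanging the bubbles, which a general boundary destroys. Without it, the relative phase has an instability that grows faster than any power of $(T-t)^{-1}$, and also an oscillatory mode. We control both through a cancellation in the mass exchange (Lemma 5) and an explicit four-dimensional system (Section 6).
- The energy estimate must hold up to a rough boundary. We use an inward-pointing, almost monotone vector field and a one-sided Rellich inequality (Lemma 2).

## 2. Preliminaries

We take $x_0=0$, with $e_2$ as the vertical direction of the graph. We construct a solution on $(0,t_0]$ that blows up as $t\downarrow0$. Then $\bar u(t_0-t)$ is the solution in the theorem.

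Write $\langle f,g\rangle=\operatorname{Re}\int f\bar g$, $\langle y\rangle=1+|y|$, $f(u)=|u|^2u$ and $f'(U)w=2|U|^2w+U^2\bar w$.

### Known facts

On any open subset of $\mathbb R^2$, equation (1) is locally well posed in $H^1_0$ [Ca, Theorem 3.6.1]. Solutions lie in $C(H^1_0)\cap C^1(H^{-1})$, depend continuously on the data, and continue as long as their $H^1$ norm is bounded. They conserve the mass and the energy $E(u)=\frac12\|\nabla u\|_2^2-\frac14\|u\|_4^4$. Uniqueness holds in $L^\infty(H^1_0)\cap W^{1,\infty}(H^{-1})$.

The following facts about $Q$ are classical; see [Kw], [We] and [MR, §1]. At infinity, $Q\sim c_Q|y|^{-1/2}e^{-|y|}$ and $Q'/Q\to-1$. Consequently
$$|\partial^\alpha Q|\lesssim Q,\qquad Q(y)Q(y+z)\lesssim Q(z).\tag2$$
Let $\Lambda=1+y\cdot\nabla$, $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. The kernel of $L_+$ is spanned by the components of $\nabla Q$, and
$$L_-Q=0,\quad L_+\Lambda Q=-2Q,\quad L_-(yQ)=-2\nabla Q,\quad L_-(|y|^2Q)=-4\Lambda Q .$$
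Let $\rho$ be the radial solution of $L_+\rho=\frac14|y|^2Q$. Then $c_0:=\langle\rho,Q\rangle=\frac18\|yQ\|_2^2>0$.

Put $L\eta=L_+\operatorname{Re}\eta+iL_-\operatorname{Im}\eta$, and let $\mathcal N$ be the following set of eight functions, counting components:
$$\mathcal N=\{Q,\ yQ,\ |y|^2Q,\ i\nabla Q,\ i\Lambda Q,\ i\rho\}.$$
The relations above give $L(i\mathcal N)\subset\operatorname{span}_{\mathbb R}\mathcal N$. There is $\mu\in(0,1)$ such that, for all $\eta\in H^1(\mathbb R^2)$,
$$\langle L\eta,\eta\rangle\ge\mu\|\eta\|_{H^1}^2-\mu^{-1}\sum_{\varphi\in\mathcal N}\langle\eta,\varphi\rangle^2 .\tag3$$

### The overlap of two tails

For $z\in\mathbb R^2$ and $R=|z|$, set
$$g_z=Q^2\,Q(\cdot+z),\qquad H=\int Q^3\,Q(\cdot+z),\qquad K=\int Q\,Q(\cdot+z).$$
We regard $H$ as a function of $z$ or of $R$.

**Lemma 1.** *As $R\to\infty$,*
$$H\sim cR^{-1/2}e^{-R}\ \ (c>0),\qquad H'\sim-H,\qquad 2K\sim RH .$$
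*There is a unique real $W_z\in H^2$, orthogonal to $\nabla Q$, with*
$$L_+W_z=3g_z-\tfrac2M\nabla H(z)\cdot yQ .$$
*It satisfies $W_{-z}(y)=W_z(-y)$ and $|\partial_y^\alpha\partial_z^\beta W_z|\lesssim He^{-0.9|y|}$. Also $|\partial^\alpha\rho|\lesssim e^{-0.9|y|}$.*

*Proof.* Take $z=Re_1$. Then $Q(y+z)/Q(z)\to e^{-y\cdot e_1}$ and $e_1\cdot\nabla Q(y+z)/Q(z)\to-e^{-y\cdot e_1}$. By (2) and dominated convergence, we obtain the claims on $H$ and $H'$.

Next,
$$-2K=\langle\Lambda Q,L_+Q(\cdot+z)\rangle=\int Q^3(y)\,(\Lambda Q)(y-z)\,dy-3\langle\Lambda Q,g_z\rangle .$$
The part $-z\cdot\nabla Q(y-z)$ of $(\Lambda Q)(y-z)$ contributes $RH'$. All other terms are $O(H)$ by (2). Hence $2K\sim RH$.

We have $\langle3g_z,\nabla Q\rangle=-\nabla H$, and $\langle h\cdot yQ,\nabla Q\rangle=-\frac M2h$ for $h\in\mathbb R^2$. So the right side of the equation for $W_z$ is orthogonal to $\ker L_+$. This gives existence and uniqueness, and uniqueness gives the symmetry.

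The right side and its derivatives are $O(He^{-0.9|y|})$. Hence all derivatives of $W_z$ are $O(H)$ in $L^\infty$. Now write $W_z=(1-\Delta)^{-1}(L_+W_z+3Q^2W_z)$. The kernel of $(1-\Delta)^{-1}$ is integrable against $e^{0.9|y|}$, which gives the decay. The same argument applies to $\rho$. ∎

### A vector field adapted to the boundary

**Lemma 2.** *There are a point $y_*=Ve_2$ and a field $\zeta\in C_c^\infty(\mathbb R^2;\mathbb R^2)$ with the following properties, where $\mathfrak B=B(y_*,20)$.*

1. *$\zeta(y)=y$ on $\mathfrak B$, and $D\zeta\,h\cdot h\ge-\frac\mu8|h|^2$ everywhere.*
2. *For small $t>0$, $t\mathfrak B\subset\Omega$. Put $Z=\zeta(\cdot/t)$ and $\mathcal A=Z\cdot\nabla+\frac12\operatorname{div}Z$. Every $w\in H^1_0(\Omega)$ with $\Delta w\in L^2(\Omega)$ satisfies*
$$\langle\mathcal Aw,\Delta w\rangle\le-\langle DZ\,\nabla w,\nabla w\rangle+\tfrac14\int(\Delta\operatorname{div}Z)|w|^2.\tag4$$

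*Proof.* Choose a smooth $\psi\ge0$ with $\psi(r)=r$ for $r\le20$, $\psi'\ge-\mu/16$, and $\psi(r)=0$ for $r\ge r_1$. Near $0$, the set $\Omega$ contains an open cone with axis $e_2$. Fix $V$ so large that this cone contains $\overline{B(y_*,r_1)}$. Choose $0\le\phi\in C_c^\infty$ with $\phi=1$ on $\mathfrak B$ and $V|\nabla\phi|\le\mu/16$. Put
$$\zeta(y)=\phi(y)\,y_*+\psi(|y-y_*|)\frac{y-y_*}{|y-y_*|}.$$
The Jacobian of the second term is symmetric, with eigenvalues $\psi'(r)$ and $\psi(r)/r$. This proves (1) of the lemma.

For small $t$, the field $Z$ is supported in the graph neighbourhood of $0$. Outside a compact subset of $\Omega$, it is a nonnegative multiple of $e_2$. So $\Phi_s=\mathrm{id}+sZ$ maps $\Omega$ into $\Omega$ for small $s\ge0$, and $w_s=w\circ\Phi_s^{-1}$ lies in $H^1_0(\Omega)$. By convexity,
$$\tfrac12\|\nabla w_s\|_2^2-\tfrac12\|\nabla w\|_2^2\ge-\langle\Delta w,w_s-w\rangle .$$
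Change variables on the left, divide by $s$, and let $s\downarrow0$. This gives
$$\tfrac12\int\operatorname{div}Z\,|\nabla w|^2-\langle DZ\,\nabla w,\nabla w\rangle\ge\langle\Delta w,Z\cdot\nabla w\rangle .$$
Finally, $\langle\Delta w,\frac12(\operatorname{div}Z)w\rangle=-\frac12\int\operatorname{div}Z\,|\nabla w|^2+\frac14\int(\Delta\operatorname{div}Z)|w|^2$. Adding this identity gives (4). ∎

### Conventions

From now on $0<t\le t_0$, with $t_0$ small, and $\ell=|\log t|$. Constants may depend on $V$ and $\zeta$. All estimates, including the $o(1)$ terms as $t\to0$, are uniform in the parameters and in the initial time chosen below.

- $O^*(\varepsilon)$ denotes a quantity bounded by $C\ell^C\varepsilon$.
- $O_y(\varepsilon)$ denotes a function $h(y)$ with $|h|+|\nabla h|\le C\ell^C\varepsilon\,e^{-|y|/2}$.

## 3. The approximate solution

Throughout, $\{j,k\}=\{1,2\}$. The sixteen parameters are $p=(\lambda_j,\sigma_j,x_j,v_j,\gamma_j,a_j)_{j=1,2}$, with $\lambda_j>0$ and $x_j,v_j\in\mathbb R^2$. Set
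$$y_j=\frac{x-x_j}{\lambda_j},\qquad\Gamma_j=\gamma_j+\frac{v_j\cdot(x-x_j)}2+\frac{\sigma_j|x-x_j|^2}{4\lambda_j},\qquad[\varphi]_j=\frac{e^{i\Gamma_j}}{\lambda_j}\varphi(y_j).$$
Direct differentiation gives
$$\lambda_j^2(i\partial_t+\Delta)[\varphi]_j=\Big[i\lambda_j^2\partial_t\varphi+\Delta\varphi-iA_j\Lambda\varphi-iB_j\cdot\nabla\varphi-\big(C_j+D_j\cdot y+\tfrac14F_j|y|^2\big)\varphi\Big]_j,\tag5$$
where
$$A_j=\lambda_j(\lambda_j'-\sigma_j),\qquad B_j=\lambda_j(x_j'-v_j),\qquad C_j=\lambda_j^2\big(\gamma_j'-\tfrac12v_j\cdot x_j'+\tfrac14|v_j|^2\big),$$
$$D_j=\tfrac12(\lambda_j^3v_j'-\lambda_j\sigma_jB_j),\qquad F_j=\lambda_j^3\sigma_j'-\lambda_j\sigma_jA_j .$$
The polynomial in (5) equals $\lambda_j^2(\partial_t\Gamma_j+|\nabla\Gamma_j|^2)$.

Let $\lambda$, $\sigma$, $x_c$ be the averages over $j$ of $\lambda_j$, $\sigma_j$, $x_j$. Put
$$z_j=\frac{x_j-x_k}\lambda,\qquad R=|z_j|,\qquad H=H(R),\qquad\theta=(\Gamma_2-\Gamma_1)(x_c).$$
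Fix $\chi\in C_c^\infty(\mathfrak B)$ equal to $1$ on $B(y_*,19)$, and let $\chi_t=\chi(\cdot/t)$. The approximate solution is
$$U=\chi_t\big([P_1]_1+[P_2]_2\big)\in C_c^\infty(\Omega),\qquad P_j=Q+a_j\rho+W_{z_j}.$$

### The regime

The common motion of the bubbles is measured by
$$X=\frac{R(t\sigma-\lambda)}{\lambda},\qquad Y=\frac{t^2R^2H}{4c_0\lambda^4},\qquad s_+=X+Y-4,\qquad s_-=2X-Y-2 .$$
With $\kappa=(4H/c_0)^{1/4}$, their difference is measured by
$$q=\Big(\theta,\ \frac{2(\lambda_1-\lambda_2)}{\lambda\kappa},\ \frac{2\lambda(\sigma_1-\sigma_2)}{\kappa^2},\ -\frac{2(a_1-a_2)}{\kappa^3}\Big).$$
Write $q=q_+\mathbf e+q_\perp$, where $\mathbf e=\frac12(1,1,1,1)$ and $q_\perp\perp\mathbf e$.

Let $\xi_j=y_*+(-1)^je_1$. We call $p$ *admissible at time $t$* if
$$|x_j-t\xi_j|\le t/\ell,\quad|tv_j-x_j|\le t/\ell^2,\quad\ell\le R\le3\ell,\quad|a_1+a_2|\le t^2,\tag{6a}$$
$$|s_-|\le\tfrac1{10},\qquad|q_\perp|\le t^{3/4},\tag{6b}$$
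$$|s_+|\le\tfrac1{10},\qquad|q_+|\le\tfrac1{10}t^{3/4}.\tag{6c}$$

For admissible parameters, $|X-2|\le\frac1{15}$, $|Y-2|\le\frac1{10}$ and $|x_1-x_2|\sim2t$. Since $Y\asymp1$, Lemma 1 gives
$$H\asymp t^2\ell^{-6},\quad R=2\ell+\tfrac{11}2\log\ell+O(1),\quad\lambda\sim t/\ell,\quad\sigma\sim1/\ell,\quad\kappa\asymp t^{1/2}\ell^{-3/2}.\tag7$$
The bound on $q$ then gives
$$|\theta|+|\sigma_1-\sigma_2|\lesssim t^{3/4},\qquad|\lambda_1-\lambda_2|\lesssim t^{5/4}\lambda,\qquad|a_j|\lesssim t^2.\tag8$$
In particular,
$$|\partial^\alpha(P_j-Q)|\lesssim t^2e^{-0.9|y|},\quad|y_1|+|y_2|\ge2\ell,\quad y_k=y_j+z_j+O\big(t^{5/4}(|y_j|+R)\big).\tag9$$

Regard $\Theta_j=\Gamma_k-\Gamma_j$ and $\tilde P_j=\frac{\lambda_j}{\lambda_k}P_k(y_k)$ as functions of $y=y_j$. The quadratic polynomial $\Gamma_2-\Gamma_1$ has gradient $b=O(1)$ at $x_c$, and its Hessian is $O^*(t^{-1/4})$ by (8). Also $x-x_c=\lambda_jy+\lambda z_j/2$. Therefore, with $\iota_1=1$ and $\iota_2=-1$,
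$$\Theta_j=\iota_j\big(\theta+\lambda b\cdot(y+z_j/2)\big)+O^*(t^{7/4}\langle y\rangle^2).\tag{10}$$
The gradient of the remainder obeys the same bound.

**Lemma 3 (mass surplus).** *For admissible parameters,*
$$\|U\|_2^2=2M+2c_0(a_1+a_2)+(1+o(1))RH .$$

*Proof.* Where $\chi_t\ne1$ we have $|y_j|\ge17\ell$, so removing the cutoff costs $O(t^6)$. Next, $\|P_j\|_2^2=M+2c_0a_j+O(H)$.

The cross term is $2\int P_1\tilde P_1\cos\Theta_1\,dy$. It equals $2K+O^*(t^3)$, by (9), (10) and
$$\int\langle y\rangle^Ce^{-0.9|y|-0.9|y+z_1|}\,dy=O^*(t^{1.8}).$$
Lemma 1 and (7) finish the proof. ∎

Define
$$m_j=(A_j,B_j,m_j^C,m_j^D,m_j^F,m_j^a)=\big(A_j,\ B_j,\ C_j-1,\ D_j-\tfrac2M\nabla H(z_j),\ F_j+a_j,\ \lambda_j^2a_j'\big).$$
The vector $m=(m_1,m_2)$ is an invertible affine function of $p'$. Put
$$\mathcal M_j=-iA_j\Lambda Q-iB_j\cdot\nabla Q-m_j^CQ-m_j^D\cdot yQ-\tfrac14m_j^F|y|^2Q+im_j^a\rho .$$

**Lemma 4 (error).** *For admissible $p$ and any value of $p'$,*
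$$\mathcal E:=i\partial_tU+\Delta U+f(U)=\sum_j\lambda_j^{-2}[\Psi_j]_j,$$
*where*
$$\Psi_j=\mathcal M_j+i\big(\lambda_j^2\partial_tW_{z_j}+g_{z_j}\Theta_j\big)+r_j+O_y(t^{7/2}+t|m|),\tag{11}$$
*and $r_j=O_y(t^{13/4})$ is real. In particular, $\Psi_j=\mathcal M_j+O_y(t^{11/4}+t|m|)$.*

*Proof.* The errors caused by the cutoff are supported where $|y_j|\ge17\ell$. They are $O_y(t^6(1+|m|))$.

For complex numbers $u_1,u_2$,
$$f(u_1+u_2)=\sum_j\big(f(u_j)+2|u_j|^2u_k+u_j^2\bar u_k\big).$$
So, up to cutoff errors, $\Psi_j$ is the bracket in (5) with $\varphi=P_j$, plus
$$P_j^3+P_j^2\tilde P_j\,(3\cos\Theta_j+i\sin\Theta_j).$$
The definitions of $\rho$ and $W_z$ give
$$\Delta P_j-P_j+P_j^3=-\tfrac14a_j|y|^2Q-3g_{z_j}+\tfrac2M\nabla H(z_j)\cdot yQ+O_y(t^4).$$
Hence
$$\Psi_j=\mathcal M_j+i\lambda_j^2\partial_tW_{z_j}+3\big(P_j^2\tilde P_j\cos\Theta_j-g_{z_j}\big)+iP_j^2\tilde P_j\sin\Theta_j+O_y(t^4+t^2|m|).$$

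We compare $P_j^2\tilde P_j$ with $g_{z_j}$ using (9). Replacing $P_j$ and $P_k$ by $Q$ costs $O(t^{3.8}e^{-0.9|y|})$. Replacing $\frac{\lambda_j}{\lambda_k}Q(y_k)$ by $Q(y+z_j)$ then costs at most
$$Ct^{5/4}(|y|+R)\,e^{-R+1.1|y|}\,Q^2=O^*(t^{13/4}\langle y\rangle e^{-0.9|y|}).$$
The same bounds hold for the gradients.

By (10), $\Theta_j$ and its gradient are $O^*(t^{3/4}\langle y\rangle^2)$. So the third term in the formula for $\Psi_j$ is real and $O_y(t^{13/4})$, and the fourth is $ig_{z_j}\Theta_j+O_y(t^4)$. This proves (11).

Finally, $\lambda_j^2|z_j'|=O^*(t+|m|)$. Thus $\lambda_j^2\partial_tW_{z_j}=O_y(t^3+t^2|m|)$, while $g_{z_j}\Theta_j=O_y(t^{11/4})$. ∎

## 4. Initial data and modulation

Fix $\tau\in(0,t_0)$ and $(\alpha,\beta)\in[-1,1]^2$. At $t=\tau$ we require
$$x_j=\tau\xi_j,\quad v_j=\xi_j,\quad s_-=0,\quad q_\perp=0,\quad s_+=\frac\alpha{10},\quad q_+=\frac{\beta\tau^{3/4}}{10},\quad\gamma_1=0,\quad\|U\|_2^2=2M.$$

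These conditions define an admissible $p(\tau)$, continuous in $(\alpha,\beta)$. Indeed, $s_\pm$ determine $X$ and $Y$. The equation $R^6H(R)=64c_0\tau^2Y$ has a unique root in $(\ell,3\ell)$, by Lemma 1. This fixes $\lambda=2\tau/R$, and $X$ fixes $\sigma$. The vector $q$ fixes the differences of the parameters and $\gamma_2$. Lastly, $\|U\|_2^2-2M$ is a quadratic polynomial in $a_1+a_2$. By Lemma 3 it has opposite signs at $\pm\tau^2$, so it has exactly one root between them, and this root is simple.

Let $u$ solve (1) with $u(\tau)=U(\tau)$. Put
$$w=u-U,\qquad N^2=\|w\|_2^2+\lambda^2\|\nabla w\|_2^2,$$
$$n_1=f(U+w)-f(U),\qquad n_2=n_1-f'(U)w .$$
Then $\partial_tw=i(\Delta w+n_1+\mathcal E)$. We define $p(t)$ by the sixteen differential equations
$$\frac d{dt}\langle w,\chi_t[\varphi]_j\rangle=0\qquad(\varphi\in\mathcal N,\ j=1,2).\tag{12}$$
Since $w(\tau)=0$, they imply the orthogonality conditions $\langle w,\chi_t[\varphi]_j\rangle=0$.

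Until the end of Section 6, we work on an interval starting at $\tau$ on which
$$p(t)\text{ is admissible and }N(t)\le t^{5/3}.\tag{13}$$

**Lemma 5.** *Under (13), the system (12) can be solved for $p'$, and $|m|=O^*(t^{11/4})$. Moreover,*
$$\lambda_j'=\sigma_j+O^*(t^{7/4}),\quad x_j'=v_j+O^*(t^{7/4}),\quad v_j'=O(H/\lambda^3),\quad\gamma_j'=\lambda_j^{-2}+O(1),\tag{14}$$
$$\sigma_j'=-a_j/\lambda^3+O^*(t^{1/4}),\tag{15}$$
$$c_0(a_1-a_2)'=-2H\theta/\lambda^2+O^*(t^{4/3}),\tag{16}$$
$$a_1+a_2=-(1+o(1))\frac{RH}{2c_0}.\tag{17}$$

*Proof.* With $\eta=\chi_t[i\varphi]_j$, equation (12) reads
$$\langle\mathcal E,\eta\rangle=-\langle w,\,i\partial_t\eta+\Delta\eta+f'(U)\eta\rangle-\langle n_2,\eta\rangle .$$
We estimate the three terms.

By (9), $|U-[Q]_j|\,|\eta|\lesssim\lambda^{-2}t^{1.8}$. Together with (5), this gives
$$\lambda_j^2\big(i\partial_t\eta+\Delta\eta+f'(U)\eta\big)=-\chi_t[L(i\varphi)]_j+O_{L^2}(|m|+t^{1.8}).$$
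The main term does not involve $p'$. It is orthogonal to $w$, because $L(i\varphi)\in\operatorname{span}_{\mathbb R}\mathcal N$.

Since $|n_2|\lesssim|U||w|^2+|w|^3$, the Gagliardo–Nirenberg inequality gives
$$\|n_2\|_1\lesssim N^2/\lambda.\tag{18}$$
Hence $\lambda^2|\langle n_2,\eta\rangle|\lesssim N^2\le t^{10/3}$.

Since $|y_1|+|y_2|\ge2\ell$, the contribution of $\Psi_k$ to $\lambda_j^2\langle\mathcal E,\eta\rangle$ is $O^*(t|m|+t^{15/4})$. Thus (12) takes the form
$$\langle\Psi_j,i\varphi\rangle=O^*(t^{10/3}+t|m|).\tag{19}$$

Pairing $\mathcal M_j$ successively with $iQ$, $iyQ$, $i|y|^2Q$, $\nabla Q$, $\Lambda Q$, $\rho$ determines $m_j^a$, $B_j$, $A_j$, $m_j^D$, $m_j^F$, $m_j^C$. The matrix of these pairings is constant, triangular and invertible, by parity and $\langle Q,\Lambda Q\rangle=0$. The system (12) is affine in $m$, and our estimates hold for every value of $m$. So its matrix is an $O^*(t)$ perturbation of this one.

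It follows that (12) is an ordinary differential equation for $p$, with right side smooth in $p$ and continuous in $(t,u)\in\mathbb R_+\times H_0^1$. Lemma 4 and (19) give $|m|=O^*(t^{11/4})$, and hence (14).

Now pair (11) with the real function $\Lambda Q$. The imaginary term drops out, so $m_j^F=O^*(t^{13/4})$. With (8), this gives (15).

Next pair (11) with $iQ$. This time $r_j$ drops out, and
$$c_0a_j'+\frac d{dt}\langle W_{z_j},Q\rangle+\lambda_j^{-2}\int g_{z_j}Q\,\Theta_j=O^*(t^{4/3}).$$
By Lemma 1, the second term is the same for $j=1$ and $j=2$. The vector $h(z)=\int g_zQ\,(y+z/2)\,dy$ is odd in $z$, and $z_2=-z_1$. So (10) gives
$$\int g_{z_j}Q\,\Theta_j=\iota_jH\theta+\lambda b\cdot h(z_1)+O^*(t^{15/4}).$$
This integral is $O^*(t^{11/4})$, so by (8) we may replace $\lambda_j^{-2}$ by $\lambda^{-2}$. When we subtract the two equations, the terms independent of $j$ cancel. This proves (16).

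Finally, $2M=\|U\|_2^2+2\langle U,w\rangle+\|w\|_2^2$. Orthogonality and (9) give $\langle U,w\rangle=O(t^2N)$. So (17) follows from Lemma 3. ∎

For later use, (14) and the definition of $X$ give
$$t\lambda'/\lambda=1+X/R+O^*(t^{7/4}),\qquad t\lambda_j'/\lambda_j=1+O(1/\ell).\tag{20}$$

## 5. The energy estimate

**Lemma 6.** *Under (13), $N^2=O^*(t^{41/12})$. In particular, $N\le\frac12t^{5/3}$.*

*Proof.* **Step 1: localized coercivity.** We claim that
$$\lambda^2\langle f'(U)w,w\rangle\le(1-\mu)\int_{t\mathfrak B}\big(\lambda^2|\nabla w|^2+|w|^2\big)+o(N^2).\tag{21}$$
Take a smooth $0\le\vartheta\le1$, equal to $1$ on $B(0,\frac14)$ and supported in $B(0,\frac12)$. Put $\vartheta_j=\vartheta((x-x_j)/t)$. These cutoffs have disjoint supports, contained in $\{\chi_t=1\}$. Define $\eta_j$ by $\vartheta_jw=[\eta_j]_j$.

Since $t/\lambda\to\infty$, orthogonality gives $\langle\eta_j,\varphi\rangle=o(N)$ for $\varphi\in\mathcal N$. Both $\lambda|\nabla\vartheta_j|$ and $\lambda|\nabla\Gamma_j|$ are $o(1)$ on $\operatorname{supp}\vartheta_j$, so
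$$\|\eta_j\|_{H^1}^2=\int\vartheta_j^2\big(\lambda^2|\nabla w|^2+|w|^2\big)+o(N^2).$$
Also $\lambda\|U-\sum_j\vartheta_j[Q]_j\|_\infty=o(1)$. Therefore
$$\lambda^2\langle f'(U)w,w\rangle=\sum_j\big(\|\eta_j\|_{H^1}^2-\langle L\eta_j,\eta_j\rangle\big)+o(N^2).$$
Now (3) gives (21).

**Step 2: the functional.** Let $G=\frac14|U+w|^4-\frac14|U|^4-\operatorname{Re}(f(U)\bar w)$. With $\mathcal A$ as in Lemma 2, define
$$I=\tfrac12\|\nabla w\|_2^2-\int G+\frac{\|w\|_2^2}{2\lambda^2}+\tfrac12\langle i\mathcal Aw,w\rangle .$$
We have
$$\big\|G-\tfrac12\operatorname{Re}\big(\bar w\,f'(U)w\big)\big\|_1\lesssim N^3/\lambda^2,\qquad|\langle i\mathcal Aw,w\rangle|\lesssim N^2/\lambda .$$
So (21) gives
$$\lambda^2I\ge(\mu/2-o(1))N^2.\tag{22}$$

**Step 3: its derivative.** The first two terms of $I$ equal $E(u)-E(U)-\langle E'(U),w\rangle$. The energy $E(u)$ is conserved and $U$ is smooth in $x$, so this expression is $C^1$ in time. Using $\partial_tu=-iE'(u)$ and $E'(U)=i\partial_tU-\mathcal E$, we find that its derivative is
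$$-\langle n_2,\partial_tU\rangle+\langle-\Delta w-n_1,i\mathcal E\rangle .$$

As a function of $(U,w)\in\mathbb C^2$, $G$ has gradient $(n_2,n_1)$. It is invariant under a common rotation of phase and homogeneous of degree four. These two properties give, respectively,
$$\langle w,in_1\rangle=\langle n_2,iU\rangle,\qquad\langle\mathcal Aw,n_1\rangle+\langle\mathcal AU,n_2\rangle=\int G\operatorname{div}Z .$$
In particular, $\frac d{dt}\frac12\|w\|_2^2=\langle n_2,iU\rangle+\langle w,i\mathcal E\rangle$.

For the last term of $I$, put $J_\varepsilon=(1-\varepsilon\Delta_\Omega)^{-1}$, where $\Delta_\Omega$ is the Dirichlet Laplacian. Then $w_\varepsilon=J_\varepsilon w$ lies in $C^1(H^1_0)$, and
$$\frac d{dt}\tfrac12\langle i\mathcal Aw_\varepsilon,w_\varepsilon\rangle=\tfrac12\langle i(\partial_t\mathcal A)w_\varepsilon,w_\varepsilon\rangle+\langle\mathcal Aw_\varepsilon,\Delta w_\varepsilon+J_\varepsilon(n_1+\mathcal E)\rangle .$$
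Apply (4), integrate in time, and let $\varepsilon\to0$. The limit is justified because $w\in C(H^1_0)$ and $n_1+\mathcal E\in C(L^2)$.

Adding the three contributions gives, in the sense of distributions,
$$\begin{aligned}I'\le{}&-\frac{\lambda'}{\lambda^3}\|w\|_2^2-\langle DZ\,\nabla w,\nabla w\rangle+\int G\operatorname{div}Z\\&+\tfrac14\int(\Delta\operatorname{div}Z)|w|^2+\tfrac12\langle i(\partial_t\mathcal A)w,w\rangle-\langle n_2,\Xi\rangle\\&+\langle-\Delta w-n_1+\lambda^{-2}w+i\mathcal Aw,\ i\mathcal E\rangle,\end{aligned}\tag{23}$$
where $\Xi=\partial_tU+\mathcal AU-i\lambda^{-2}U$.

**Step 4: the three lines of (23).** On $t\mathfrak B\supset\operatorname{supp}U$ we have $Z=x/t$. By (20) and Lemma 2, $t\lambda^2$ times the first line is at most
$$-\|w\|_2^2-\lambda^2\int_{t\mathfrak B}|\nabla w|^2+\lambda^2\langle f'(U)w,w\rangle+\big(\tfrac\mu8+o(1)\big)N^2 .$$
By (21), this is at most $(\frac\mu8+o(1))N^2$.

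In the second line, the first two terms are $O(N^2/t^3)$ and $O(N^2/(t\lambda))$. Both are $o(N^2/(t\lambda^2))$. For the third, note that $\partial_t+\frac xt\cdot\nabla$ annihilates $\chi_t$. Hence
$$\Xi=\chi_t\sum_j\Big[\partial_tP_j+\Big(\frac1t-\frac{\lambda_j'}{\lambda_j}\Big)\Lambda P_j+\frac{x_j-tx_j'}{t\lambda_j}\cdot\nabla P_j+i\Big(\partial_t\Gamma_j+\frac xt\cdot\nabla\Gamma_j-\frac1{\lambda^2}\Big)P_j\Big]_j .$$
Here $\partial_tP_j=O_y(t^{3/4})$. The next two coefficients are $O(1/(t\ell))$, by (20), (14) and (6a). The last coefficient is
$$\lambda_j^{-2}-\lambda^{-2}+O^*(\langle y\rangle^2)=O^*(t^{-3/4}\langle y\rangle^2),$$
by (5), Lemma 5 and (8). Thus $\|\Xi\|_\infty\lesssim1/(t\ell\lambda)$, and (18) gives $\langle n_2,\Xi\rangle=o(N^2/(t\lambda^2))$.

For the third line, Lemmas 4 and 5 give $\|\mathcal E\|_2+\lambda\|\nabla\mathcal E\|_2=O^*(\lambda^{-2}t^{11/4})$. Also $\|n_1\|_2\lesssim N/\lambda^2$. So this line is $O^*(\lambda^{-4}Nt^{11/4})=O^*(t^{5/12})$.

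Combining these bounds with (22), we obtain
$$I'\le\frac I{2t}+O^*(t^{5/12}).$$
Since $I(\tau)=0$, integration gives $I=O^*(t^{17/12})$. Then (22) proves the lemma. ∎

## 6. Dynamics of the parameters

**Lemma 7.** *Under (13), all inequalities in (6a) and (6b) are strict. If $|s_+|=\frac1{10}$, then $|s_+|'>0$. If $|q_+|=\frac1{10}t^{3/4}$, then $(t^{-3/4}|q_+|)'>0$.*

*Proof.* **Positions.** By (14) and (7), $(tv_j-x_j)'=O(\ell^{-3})$. Integrating from $\tau$ gives $|tv_j-x_j|\lesssim t\ell^{-3}$. Then $(x_j/t)'=O(t^{-1}\ell^{-3})$, so $|x_j/t-\xi_j|\lesssim\ell^{-2}$. The bounds on $R$ and $a_1+a_2$ are strict by (7) and (17). This proves the claim for (6a).

**The common scale.** We have $t|x_1-x_2|'/|x_1-x_2|=1+O(\ell^{-2})$. With (20), this yields
$$tR'=-X+o(1).$$
By (15) and (17), the mass surplus produces the acceleration
$$\sigma'=(1+o(1))\frac{RH}{4c_0\lambda^3}.$$
Differentiate $X$ and $Y$, using these two formulas, (20) and $H'\sim-H$. We get
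$$tX'=-X+Y+o(1),\qquad tY'=Y(X-2)+o(1).$$
Equivalently,
$$ts_+'=s_++(X-2)(Y-2)+o(1),\qquad ts_-'=-2s_--(X-2)(Y-2)+o(1).$$
Since $|(X-2)(Y-2)|\le\frac1{150}$, we have
$$|ts_+'-s_+|\le\tfrac1{100},\qquad|ts_-'+2s_-|\le\tfrac1{100}.$$
The first inequality gives the claim on $s_+$. The second, with $s_-(\tau)=0$, gives $|s_-|\le\frac1{200}$.

**The relative motion.** By (14) and (15), $v_j'$ and $\sigma_j'$ are $O^*(1/t)$. So the derivative of $\Gamma_j(x_c)-\gamma_j$ is $O^*(1)$, and
$$\theta'=\lambda_2^{-2}-\lambda_1^{-2}+O^*(1)=2(\lambda_1-\lambda_2)/\lambda^3+O^*(1).$$
Also $t\kappa'/\kappa=X/4+o(1)$. Combining these facts with (14)–(16) gives
$$q'=\frac\kappa{\lambda^2}Sq+\frac1t\,\nu q+O^*(t^{-1/6}),\tag{24}$$
where $S(q_0,q_1,q_2,q_3)=(q_1,q_2,q_3,q_0)$ and
$$\nu=\operatorname{diag}\big(0,\ -1-\tfrac X4,\ 1-\tfrac X2,\ -\tfrac{3X}4\big)+o(1).$$
Because $|X-2|\le\frac1{15}$, the entries of the diagonal matrix $\nu$ lie in $[-2,\frac1{10}]$.

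The shift $S$ is orthogonal and fixes $\mathbf e$. For $h\perp\mathbf e$,
$$Sh\cdot h=(h_0+h_2)(h_1+h_3)=-(h_0+h_2)^2\le0 .$$
So (24) implies, wherever $q_\perp\neq0$,
$$|q_\perp|'\le\frac{|q_\perp|}{10t}+\frac{2|q_+|}t+O^*(t^{-1/6})\le\big(\tfrac3{10}+o(1)\big)t^{-1/4}.$$
Since $q_\perp(\tau)=0$, we get $|q_\perp|\le\frac12t^{3/4}$.

Finally, $q_+'=\kappa\lambda^{-2}q_++O(t^{-1/4})$, and $\kappa\lambda^{-2}\gtrsim t^{-3/2}$ by (7). This gives the claim on $q_+$. ∎

## 7. Proof of the theorem

**Shooting.** Fix $t_0$ small enough for Lemmas 2–7, and let $\tau<t_0$. Let $t^*(\alpha,\beta)\in[\tau,t_0]$ be the largest time up to which (13) holds. The $H^1$ bound on $u$ and Lemma 5 show that $u$ and $p$ continue slightly beyond $t^*$.

Suppose that $t^*<t_0$ for every $(\alpha,\beta)\in[-1,1]^2$. By Lemmas 6 and 7, one of the inequalities (6c) is an equality at $t^*$. Hence
$$(\alpha,\beta)\longmapsto\big(10s_+,\ 10t^{-3/4}q_+\big)\big|_{t=t^*}$$
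maps the square into its boundary.

By Lemma 7, any equality in (6c) is followed at once by a transversal exit. Since $u$ and $p$ depend continuously on the data, $t^*$ is continuous, and so is the map. On the boundary of the square, $t^*=\tau$ and the map is the identity. This contradicts Brouwer's no-retraction theorem.

Therefore, for every $\tau$, some choice of $(\alpha,\beta)$ gives (13) on all of $[\tau,t_0]$.

**Passage to the limit.** Let $\tau_n\downarrow0$, and let $(u_n,p_n)$ be the corresponding solutions and parameters. On compact subintervals of $(0,t_0]$, the sequence $u_n$ is bounded in $L^\infty(H^1_0)\cap W^{1,\infty}(H^{-1})$. After a common multiple of $2\pi$ is subtracted from $\gamma_1$ and $\gamma_2$, the sequence $p_n$ is bounded in $C^1$ there.

By the Arzelà–Ascoli theorem, along a subsequence, $p_n\to p$ locally uniformly and $u_n(t)\rightharpoonup u(t)$ in $H^1_0$ for every $t$. By Rellich's theorem, $u_n(t)\to u(t)$ in $L^4_{\rm loc}$, so $u$ solves (1). By the uniqueness statement of Section 2, $u\in C((0,t_0];H_0^1(\Omega))$ and its mass is constant.

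The bounds (13) pass to the limit. With (9), they give
$$\big\|u(t)-[Q]_1-[Q]_2\big\|_{H^1(\mathbb R^2)}=O^*(t^{2/3}).$$
Moreover, $\lambda_j\sim t/|\log t|$, $x_j=t\xi_j+o(t)$, and $|x_1-x_2|/\lambda_j\to\infty$. It follows that $\|u\|_2^2=2M$ and that, as $t\downarrow0$,
$$|u(t)|^2\rightharpoonup2M\delta_0,\qquad\|\nabla u(t)\|_2\sim\sqrt2\,\|\nabla Q\|_2\,\frac{|\log t|}t .$$
The solution $\bar u(t_0-t)$, with $T=t_0$, has all the stated properties. ∎
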